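\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[unicode]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{constr}[subsection]{Construction}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\V}{\mathbf V}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\kq}{\mathrm{kq}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Witt}{\mathrm W}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Gor}{\mathrm{Gor}}
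\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}

\title{A Pontryagin--Thom theorem for Gorenstein subschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety over an infinite perfect field of characteristic not $2$, and let $c\geq3$. For affine $X$, we prove that the very effective hermitian K-group $\kq^{2c,c}(X)$ is the set of oriented Gorenstein subschemes of $X$ of codimension $c$, taken up to concordance. For quasi-projective $X$, we prove that this group and its twists are generated by integral Gorenstein subvarieties. This determines the cycle classes that are combinations of subcanonical Gorenstein subvarieties; twice any class is one. On large Grassmannians we compute the subgroup generated by all Gorenstein subvarieties, and find that it is proper in every codimension $c\geq4$.
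\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thom \cite{Thom} classified the submanifolds of a manifold, up to concordance, by maps to a Thom space, and he used this to decide which homology classes are carried by submanifolds. The corresponding question for algebraic cycles goes back to Borel and Haefliger \cite{BH}. On a smooth complex projective variety, cycles of less than half the dimension are combinations of smooth subvarieties, by a theorem of Koll\'ar and Voisin \cite{KV}; a version with denominators is due to Kleiman \cite{Kleiman}. In higher dimension there are obstructions, first found by Hartshorne, Rees and Thomas \cite{HRT}.

Motivic homotopy theory suggests a class of singularities for which one might hope for a complete answer. Hoyois, Jelisiejew, Nardin and Yakerson \cite[Theorem~7.12]{HJNY} recover the very effective hermitian K-theory spectrum $\kq$ from finite Gorenstein covers with trivialized dualizing sheaf. To reach a cohomology group from their model one has to group complete, localize and deloop, so the model does not produce subschemes of a given variety.

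In this article we show that, from codimension $3$ on, none of these operations is needed. Call a Gorenstein subscheme $Z\subset X$ \emph{oriented} if $\omega_{Z/X}$ is trivialized. Let $\Gor^c(X)$ be the set of oriented Gorenstein subschemes of codimension $c$, where two of them are identified if they are the fibers over $0$ and $1$ of such a subscheme of $X\times\A^1$. Our main result (Theorem~\ref{thm:affine}) is that for $X$ smooth affine and $c\geq3$ the fundamental class is a bijection
\[
\Gor^c(X)\xrightarrow{\ \sim\ }\kq^{2c,c}(X).
\]
There is no bound on $\dim X$ in terms of $c$. Every class is carried by a single subscheme, which can be taken reduced, and this subscheme is unique up to concordance.

On a projective variety one must allow differences, since subschemes have nonnegative degree. For every smooth quasi-projective $X$, every line bundle $L$ and every $c\geq3$, we prove that the twisted group $\kq^{2c,c}(X,L)$ is generated by \emph{integral} Gorenstein subvarieties (Theorem~\ref{thm:generation}). This solves the Borel--Haefliger problem for subcanonical Gorenstein subvarieties, meaning those whose dualizing sheaf is restricted from $X$. They generate the subgroup
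\[
\sum_L\operatorname{im}\bigl(\kq^{2c,c}(X,L)\to\CH^c(X)\bigr),
\]
which contains $2\,\CH^c(X)$ (Corollary~\ref{cor:cycles}). The factor $2$ cannot be removed, even if all Gorenstein subvarieties are allowed. On a large complex Grassmannian they generate exactly the classes whose Steenrod square is divisible by the hyperplane class (Theorem~\ref{thm:grass}). The generation theorem is false for $c=2$ (Remark~\ref{rem:two}).

The proofs rest on a hermitian version of Bourbaki's method of replacing a module by an ideal \cite[VII, \S4.9]{Bourbaki}. We place a self-dual sheaf on a complete intersection $W$ in which it has codimension $3$. Its projective dimension over $W$ is usually infinite. Nevertheless, algebraic surgery in the sense of Ranicki \cite{Ranicki} turns it into a complex that behaves like a skew-symmetric matrix of odd size, and this complex has a Pfaffian subscheme.

For honest skew-symmetric matrices this is the construction of Buchsbaum and Eisenbud \cite{BE}, globalized in codimension $3$ by Walter \cite{Walter} and by Eisenbud, Popescu and Walter \cite{EPW}. Another way to obtain Gorenstein schemes from sheaves of odd rank appears in \cite{MNP}. The idea of adding a fixed object and then deforming a bilinear form to an algebra comes from \cite[\S3]{HJNY}. The closest precedent that we know for Theorem~\ref{thm:affine} is the work of Asok and Fasel \cite{AF}, which relates subschemes with trivialized conormal sheaf to motivic cohomotopy.

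\begin{rem}
We only treat the bidegrees $(2c,c)$, and we make no claim about higher homotopy groups of spaces of Gorenstein subschemes. Outside the affine case we obtain generators, but not relations.
\end{rem}

\subsection*{Conventions}
The base field $k$ is infinite and perfect, of characteristic not $2$. Schemes are quasi-projective over $k$ and come with a very ample line bundle $\sO(1)$, which we take to be trivial on affine schemes. The letter $X$ denotes a smooth connected variety. Complexes are graded cohomologically, and $H^i$ of a complex is its cohomology sheaf. The empty scheme has every codimension.

\section{Gorenstein subschemes and symmetric sheaves}

This section fixes the language of forms and surgery, and reduces self-dual complexes to self-dual sheaves.

\begin{defn}
Let $L$ be a line bundle on $X$. An \emph{$L$-oriented Gorenstein subscheme} of codimension $c$ is a Gorenstein closed subscheme $Z\subset X$ of pure codimension $c$, together with a line bundle $M$ on $X$ and an isomorphism $M^{2}|_Z\simeq\omega_{Z/X}\otimes L$. If $L=M=\sO_X$, we call $Z$ \emph{oriented}.
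\end{defn}

Let $T$ be a Gorenstein scheme with a line bundle $L$, and let $n\geq0$. On the stable $\infty$-category $D^b(T)$ of bounded coherent complexes, put
\[
DE=R\sHom(E,L)[n],\qquad \sQ(E)=\hom(E\otimes E,L[n])^{hC_2}.
\]
Since $2$ is invertible, $\pi_i\sQ(E)=\Hom(E,DE[-i])^{C_2}$. An \emph{$n$-dimensional Poincar\'e object} is a complex $E$ with a point $q$ of $\sQ(E)$ inducing $E\simeq DE$. The hyperbolic object on $P$ is $\hyp P=P\oplus DP$.

If $W\subset X$ is a local complete intersection of codimension $r$, we always equip it with the line bundle $L_W=\omega_{W/X}\otimes L$. By Grothendieck duality, $n$-dimensional Poincar\'e objects on $W$ push forward to $(n+r)$-dimensional ones on $X$.

\begin{constr}\label{constr:surgery}
A \emph{surgery datum} on $(E,q)$ is a map $f\colon P\to E$ with a null-homotopy $h$ of $f^*q$. The result of the surgery is the Poincar\'e object
\[
E_{f,h}=\fib(\cofib f\to DP);
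\]
see \cite{Ranicki} and \cite[\S2.4]{CDH}. We use the following standard properties.
\begin{enumerate}
\item Surgery commutes with orthogonal sums and with pullbacks of finite Tor-dimension. In the Grothendieck--Witt group, $[E_{f,h}]=[E]-[\hyp P]$.
\item Surgeries are the same thing as cobordisms, so they can be reversed and composed. One recovers $E$ from $E_{f,h}$ by a surgery along $DP[-1]$. A surgery along $P$ followed by one along $P'$ is a surgery along an extension of $P'$ by $P$.
\item Given any $f\colon P\to E$, let $K$ be the fiber of the induced map $P\to DP$. For every $P'\to K$, the pullback of $q$ to $P'$ is null-homotopic, because its adjoint $P'\to DP'$ is zero.
\end{enumerate}
We apply (3) by truncating a resolution of $K$. A complex in $D^{\leq m}$ has a resolution with terms $\sO(-a_i)^{r_i}$ in degrees $i\leq m$, where the $a_i$ can successively be taken as large as we wish.
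\end{constr}

\begin{lem}\label{lem:sheaf}
An $n$-dimensional Poincar\'e object $E\in D^{\leq0}(T)$ with support of codimension $\geq n$ is a sheaf. Every $n$-dimensional Poincar\'e object that is a sheaf is Cohen--Macaulay of pure codimension $n$.
\end{lem}

\begin{proof}
We have $\sExt^i(H^jE,L)=0$ for $i<n$, so $E\simeq DE$ lies in $D^{\geq0}$. If $E$ is a sheaf, then $\sExt^i(E,L)=0$ for $i\ne n$, which is the second assertion.
\end{proof}

We call these objects \emph{symmetric sheaves}. Forms on such a sheaf $\sF$ are just symmetric maps $\sF\to\sExt^n(\sF,L)$. In particular, a symmetric sheaf on $X$ that is an $\sO_W$-module is the same thing as a symmetric sheaf on $W$.

An $L$-oriented Gorenstein subscheme gives the symmetric sheaf $\theta_Z=M|_Z$, with the form $\theta_Z\otimes\theta_Z\to\omega_{Z/X}\otimes L\to L[c]$. Conversely, suppose that a symmetric sheaf is presented as a quotient $M|_Z$ of a line bundle. Then $Z$ is Cohen--Macaulay and $M|_Z\simeq\omega_{Z/X}\otimes L\otimes M^{-1}$, so $Z$ is an $L$-oriented Gorenstein subscheme.

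\begin{defn}
Fix $c$. The \emph{ends} of $X\times\A^1$ are $X\times\{0\}$ and $X\times\{1\}$. A closed subset of $X\times\A^1$ is \emph{admissible} if it has codimension $\geq c$ and its intersection with each end has codimension $\geq c$ in that end. A \emph{concordance} of symmetric sheaves of codimension $c$ is such a sheaf on $X\times\A^1$ with admissible support. Concordances of oriented Gorenstein subschemes are defined in the same way.
\end{defn}

A concordance is Cohen--Macaulay, hence Tor-independent of the ends, and so it restricts to two objects of the same kind on $X$. The word \emph{concordant} refers to the equivalence relation generated by such pairs.

For $Y\subset X$ closed, let $\GW^c_Y(X,L)$ be the Grothendieck--Witt group of $c$-dimensional Poincar\'e objects supported on $Y$.

\begin{lem}\label{lem:middle}
If $Y\subset X$ is a local complete intersection of codimension $c$, then $\GW^c_Y(X,L)$ is generated by symmetric sheaves that are $\sO_Y$-modules.
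\end{lem}

\begin{proof}
Pushforward from $D^b(Y)$ to complexes on $X$ supported on $Y$ is bijective on $K_0$, and on Witt groups by Gille's d\'evissage theorem \cite{Gille}. By the exact sequence $K_0\to\GW\to\Witt\to0$, it is surjective on Grothendieck--Witt groups.

So let $E$ be a $0$-dimensional Poincar\'e object on $Y$, and suppose that its top cohomology is in degree $m>0$. Choose $P=\sO_Y(-a)^r[-m]\to E$ surjective on $H^m$. Since $DP$ lies in degree $-m$, the fiber $K$ of $P\to DP$ is in $D^{\leq m}$, and $H^mK\to H^mP$ is onto. By Construction~\ref{constr:surgery}(3), after changing $P$ we may assume that the form vanishes on it.

The result of the surgery is in $D^{\leq m-1}$, because both $\cofib(P\to E)$ and $DP[-1]$ are. Its class differs from $[E]$ by a multiple of the class of the symmetric sheaf $\hyp\sO_Y(-a)$. After finitely many steps we reach $D^{\leq0}$, and Lemma~\ref{lem:sheaf} applies.
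\end{proof}

\section{Very effective hermitian K-theory with supports}

The motivic spectrum $\KQ$ represents Grothendieck--Witt theory, with or without supports \cite{Schlichting17}, and $\kq$ is its very effective cover. The group $\kq^{p,q}(X,L)$ is the reduced cohomology of the Thom space of $L$ in bidegree $(p+2,q+1)$.

We need two facts about a finitely generated field $F/k$. First, $\kq^{p,q}(F)=0$ for $p>q$, since very effective spectra are connective. Second, $\kq^{1,1}(F)=K_1^{MW}(F)$, and this group is generated by the symbols $[u]$ with $u\in F^\times$. The latter holds because the unit of $\kq$ is an isomorphism on $\underline\pi_0$; see \cite{Bachmann}, \cite[\S10]{HJNY} and \cite{Morel}.

Put $\GW^c_{(c)}(X,L)=\colim_Y\GW^c_Y(X,L)$, where $Y$ runs over the closed subsets of codimension $\geq c$.

\begin{lem}\label{lem:onto}
If $Y$ has codimension $\geq c$, then $\kq^{2c,c}_Y(X,L)\simeq\GW^c_Y(X,L)$. The resulting map $\GW^c_{(c)}(X,L)\to\kq^{2c,c}(X,L)$ is surjective.
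\end{lem}

\begin{proof}
Stratify $Y$ by smooth schemes on which $L$ and the normal bundles are trivial. By homotopy purity, the spectrum that corepresents cohomology with supports in $Y$ in bidegree $(2c,c)$ is an iterated extension of spectra $\Sigma^{2j,j}\Sigma^\infty S_+$, with $S$ smooth and $j\geq0$. It is thus very effective, and so it has the same maps to $\kq$ as to $\KQ$.

The coniveau filtration of $\colim_Y\kq^{2c,c}(X-Y,L)$ is finite. Its graded pieces are subquotients of sums of groups $\kq^{2i,i}(k(x))$, where $x$ has codimension $c-i$ and $i\geq1$. These groups vanish, which proves surjectivity.
\end{proof}

Thus a symmetric sheaf of codimension $c$ has a class $[\sF]\in\kq^{2c,c}(X,L)$, and we set $[Z]=[\theta_Z]$. By homotopy invariance, concordant objects have the same class. The next lemma is a converse, in the spirit of the homotopy coniveau tower \cite{Levine}.

\begin{lem}\label{lem:kernel}
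Suppose that $\xi\in\GW^c_{(c)}(X)$ vanishes in $\kq^{2c,c}(X)$. Then there are an admissible $\Sigma$ and a class in $\GW^c_\Sigma(X\times\A^1)$ whose restrictions to the ends are $\xi$ and $0$ in $\GW^c_{(c)}(X)$.
\end{lem}

\begin{proof}
Let $T=X\times\A^1$, let $\partial T$ be the union of the ends, and let $e$ be the presheaf of spectra represented by $\Sigma^{2c,c}\kq$. The map
\[
e_\Sigma(T)\to e(T)\times_{e(\partial T)}e_{\Sigma\cap\partial T}(\partial T)
\]
has as cofiber the relative cohomology spectrum $e(T-\Sigma,\partial T-\Sigma)$. For $\Sigma$ large, the pair $(\xi,0)$ lifts to a point of the fiber product. By Lemma~\ref{lem:onto}, it is therefore enough to prove
\[
\colim_\Sigma\kq^{2c,c}(T-\Sigma,\partial T-\Sigma)=0.
\]

Let $x\in X$ have codimension $c-i$ and residue field $F$. The fiber over $x$ of the intersection of all the $T-\Sigma$ is empty if $i\leq0$, and it is $\A^1_F$ if $i\geq2$. If $i=1$, it is the semilocalization $S$ of $\A^1_F$ at $\{0,1\}$. Filtering by codimension in $X$ and using purity, we are reduced to the vanishing of
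\[
\kq^{2i,i}(\A^1_F,\{0,1\})\quad(i\geq2)\qquad\text{and}\qquad\kq^{2,1}(S,\{0,1\}).
\]
The first group is $\kq^{2i-1,i}(F)=0$. The second lies in an exact sequence
\[
\kq^{1,1}(S)\to K_1^{MW}(F)^2\to\kq^{2,1}(S,\{0,1\})\to\kq^{2,1}(S).
\]
The first map is onto, since a unit of $S$ can take any two nonzero values at $0$ and $1$. A class in $\kq^{2,1}(S)$ vanishes at the generic point. It is therefore supported on $\{0,1\}$, and so it comes from $\kq^{2,1}(\A^1_F)=0$.
\end{proof}

\section{Pfaffians of Poincar\'e complexes}

Throughout this section, $T$ is an equidimensional Gorenstein scheme with a line bundle $L$, and Poincar\'e objects are $3$-dimensional.

\begin{defn}
A Poincar\'e object $G\in D^{\leq0}(T)$ is \emph{Pfaffian} if there are a line bundle $M$ on $T$ and an open set $T^\circ$, with complement of codimension $\geq3$, such that $H^0G=0$ and $H^{-1}G\simeq M$ on $T^\circ$.
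\end{defn}

\begin{constr}\label{constr:pf}
To a Pfaffian object $G$ we attach a symmetric sheaf $\Pf(G)$ supported on $T-T^\circ$, together with an exact sequence
\[
H^{-1}G\to M\to\Pf(G)\to H^0G\to0.
\]
Since $\sExt^i(H^0G,L)=0$ for $i\leq2$, self-duality gives $G\in D^{[-2,0]}$ and
\[
N:=H^{-2}G\simeq\sExt^1(G,L)\simeq\sHom(H^{-1}G,L).
\]
This sheaf has depth $\geq2$ along $T-T^\circ$ and agrees with $M^{-1}\otimes L$ on $T^\circ$. Hence $N\simeq M^{-1}\otimes L$. From now on we identify $M$ with $N^{-1}\otimes L$.

The space of forms on $N[2]$ is contractible, so the truncation map $N[2]\to G$ is uniquely a surgery datum. Let
\[
\Pf(G)=\fib(\tau_{\geq-1}G\to M[1])
\]
be the result. The induced map $H^{-1}G\to M$ is the biduality map up to sign, so it is invertible on $T^\circ$. Thus $\Pf(G)$ lies in $D^{\leq0}$ and is supported on $T-T^\circ$. By Lemma~\ref{lem:sheaf} it is a sheaf, and the exact sequence follows.
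\end{constr}

\begin{lem}\label{lem:pf}
Let $G$ be Pfaffian.
\begin{enumerate}
\item If $H^0G=0$, then $\Pf(G)=M|_Z$ for a Gorenstein subscheme $Z\subset T$ of codimension $3$.
\item If $\sF$ is a symmetric sheaf, then $\Pf(\sF\perp G)\simeq\sF\perp\Pf(G)$.
\item Let $T_0\subset T$ be a Cartier divisor such that $T_0-T^\circ$ has codimension $\geq3$ in $T_0$. Then $G|_{T_0}$ is Pfaffian and $\Pf(G|_{T_0})\simeq\Pf(G)|_{T_0}$, compatibly with the maps from $M$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two assertions are immediate from the construction. In (3), the map of line bundles $N|_{T_0}\to H^{-2}(G|_{T_0})$ is invertible on $T_0\cap T^\circ$, hence everywhere. So the surgery datum for $G$ restricts to the one for $G|_{T_0}$.
\end{proof}

\begin{ex}\label{ex:skew}
Let $E$ be a vector bundle of rank $2m+1$. By the Koszul sign rule, $\pi_1\sQ(E[1])$ is the group of skew forms $\Phi\in\Gamma(\Lambda^2E^*\otimes L)$. Surgery on the zero object along $(E[1],\Phi)$ gives the complex
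\[
\partial\Phi=[E\xrightarrow{\Phi}E^*\otimes L]
\]
in degrees $-2$ and $-1$. The \emph{degeneracy scheme} $Z(\Phi)$ is defined by the Pfaffians of size $2m$; its points are those where $\Phi$ has corank $\geq3$. Away from $Z(\Phi)$, these Pfaffians identify the cokernel of $\Phi$ with $M=\det E^*\otimes L^{m+1}$. If $Z(\Phi)$ has codimension $\geq3$, then $\partial\Phi$ is Pfaffian and $\Pf(\partial\Phi)=M|_{Z(\Phi)}$, as in \cite{BE}.
\end{ex}

\begin{constr}\label{constr:presentation}
A \emph{presentation} of a symmetric sheaf $\sF$ is a complex of vector bundles $P=[P_1\xrightarrow{A}P_0]$ in degrees $-1$ and $0$, with $\rk P_1-\rk P_0$ odd, together with a map $f\colon P\to\sF$ that is bijective on $H^0$.

A skew form $\Psi$ on $P_1$ gives an element of $\pi_1\sQ(P)$ through $P\to P_1[1]$. It therefore changes a null-homotopy $h$ of $f^*q$ to another one, $h+\Psi$. Over an affine scheme, null-homotopies exist and this action is transitive. Indeed, $P^*\otimes P^*$ lies in degrees $\leq2$, with top term $P_1^*\otimes P_1^*$.

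Given $h$, put $G=\sF_{f,h}$. Then $G\in D^{\leq-1}$, since $\cofib f$ and $DP[-1]$ are. On $U=T-\supp\sF$ we have $P\simeq E[1]$, where $E=\ker A|_U$ is a vector bundle of odd rank. Hence $G|_U=\partial\Phi$ for a skew form $\Phi$ on $E$, and replacing $h$ by $h+\Psi$ replaces $\Phi$ by $\Phi+\Psi|_E$. The line bundle $\det E$ extends to $T$ as $\det P_1\otimes\det P_0^{-1}$. Consequently, $G$ is Pfaffian as soon as $Z(\Phi)\subset U$ has codimension $\geq3$.
\end{constr}

\begin{lem}\label{lem:bertini}
Let $\Phi$ be a skew form on a vector bundle $E$ of odd rank over an equidimensional scheme $U$. Let $\V$ be a finite-dimensional vector space of sections generating $\Lambda^2E^*\otimes L$, and let $\Psi\in\V$ be general.
\begin{enumerate}
\item The scheme $Z(\Phi+\Psi)$ has pure codimension $3$.
\item Suppose that $U$ is smooth. Suppose also that, over $\bar k$, the sections in $\V$ take arbitrary values at any two points and have arbitrary $1$-jets at any point. Then $Z(\Phi+\Psi)$ is generically smooth. If $\dim U\geq4$, its intersection with each geometric component of $U$ is irreducible or empty.
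\end{enumerate}
\end{lem}

\begin{proof}
We may assume $k=\bar k$, $U$ irreducible and $\rk E\geq3$. Skew matrices of odd size and corank $\geq3$ form an integral variety of codimension $3$, and any pullback of it has codimension $\leq3$. The incidence scheme $I\subset U\times\V$ is therefore irreducible of codimension $3$, which gives (1).

In (2), the hypothesis on jets gives a point at which $I\to\V$ is smooth. The non-smooth locus then has smaller dimension than $I$, so it contains no component of a general fiber. The hypothesis on pairs of points shows that the complement of the diagonal in $I\times_\V I$ is irreducible. If the generic fiber has positive dimension, it follows that it is geometrically irreducible.
\end{proof}

\section{Generation by Gorenstein subvarieties}

\begin{thm}\label{thm:generation}
Let $X$ be a smooth quasi-projective variety, $L$ a line bundle on $X$, and $c\geq3$. Then $\kq^{2c,c}(X,L)$ is generated by the classes of integral $L$-oriented Gorenstein subschemes of codimension $c$.
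\end{thm}

We already know that symmetric sheaves generate. The plan is to add to such a sheaf an ordinary Pfaffian subscheme, and then to deform the sum to a cyclic sheaf.

\begin{prop}\label{prop:deform}
Let $W\subset X$ be a complete intersection of $c-3$ sections of $\sO(e)$, and let $Y\subset W$ be closed of pure codimension $3$. Assume that $W$ is smooth outside $Y$ and at the generic points of $Y$. Let $\sF$ be a symmetric sheaf of codimension $3$ on $W$, supported on $Y$.
\begin{enumerate}
\item There are $L$-oriented Gorenstein subschemes $Z,Z'\subset X$ of codimension $c$, with integral connected components, such that $\sF\perp\theta_{Z'}$ is concordant to $\theta_Z$.
\item If $X$ is affine and $L=\sO_X$, then $Z$ and $Z'$ can be taken oriented, with $Z'$ concordant to the empty subscheme.
\end{enumerate}
\end{prop}

\begin{proof}
We work on $W$, with the line bundle $L_W$. Note that $W$ is normal and that $L_W$ is restricted from $X$. Put $U=W-Y$.

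\emph{Step 1: the presentation.}
Start with any presentation $P\to\sF$. As $DP\in D^{\leq-2}$, the fiber $K$ of $P\to DP$ lies in $D^{\leq0}$ and has $H^0K=\sF$. Replace $P$ by the terms of degrees $-1$ and $0$ of a resolution of $K$. By Construction~\ref{constr:surgery}(3), we get a null-homotopy $h$, and we can take $P_0=\sO(-a)^r$ and $P_1=\sO(-b)^s$, with $b\geq a$ and $L_W(2b)$ very ample.

Enlarge $P_1$ by copies of $\sO(-b)$ on which $A$ is zero. In this way we arrange that $s-r$ is odd, and that there is a map $B\colon P_1\to P_0$ which is zero on the old summands and surjective on the new ones. Let $V\subset\Gamma(L_W(2b))$ be a finite-dimensional space defining an immersion, and put $\V=\Lambda^2k^s\otimes V$. This is a space of skew forms on $P_1$. Its restriction to any subbundle of odd rank of $P_1|_U$ satisfies all the hypotheses of Lemma~\ref{lem:bertini}.

\emph{Step 2: two families.}
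For $\Psi\in\V$, define two Poincar\'e objects on $W\times\A^1$, where $t$ is the coordinate on $\A^1$:
\begin{center}
\begin{tabular}{llll}
name & surgery on & along & null-homotopy\\
\midrule
$G$ & $\sF$ & $tf\colon P\to\sF$ & $t^2h+\Psi$\\
$G'$ & $0$ & $[A+tB\colon P_1\to P_0]$ & $\Psi$
\end{tabular}
\end{center}
Both lie in $D^{\leq0}$, and their fibers over $t=0$ satisfy $G_0=\sF\perp G'_0$. On $U\times\A^1$ we have
\[
G=\partial(t^2\Phi+\Psi|_{\ker A}),\qquad G'=\partial(\Psi|_{\ker(A+tB)}).
\]
For general $\Psi$, Lemma~\ref{lem:bertini}(1) shows that both degeneracy schemes have codimension $3$ in $U\times\A^1$ and in its two ends. Both kernels have determinant $\det P_1\otimes\det P_0^{-1}$. Hence $G$ and $G'$ are Pfaffian, with $M$ pulled back from $X$.

By Lemma~\ref{lem:pf}, the pushforwards of $\Pf(G)$ and $\sF\perp\Pf(G')$ to $X\times\A^1$ are concordances
\[
\Pf(G_1)\ \sim\ \sF\perp\Pf(G'_0)\ \sim\ \sF\perp\Pf(G'_1).
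\]
The objects $G_1$ and $G'_1$ come from presentations of $\sF$ and of $0$, so they lie in $D^{\leq-1}$. Thus $\Pf(G_1)=\theta_Z$ and $\Pf(G'_1)=\theta_{Z'}$ for $L$-oriented Gorenstein subschemes $Z$ and $Z'$.

\emph{Step 3: integrality.}
We claim that for general $\Psi$ the subscheme $Z$ contains no generic point $\eta$ of $Y$. The ring $\sO_{W,\eta}$ is regular. Let $\kappa$ be its residue field, and let a bar denote derived restriction to $\kappa$.

Since $\cofib f\in D^{\leq-2}$, the map $\bar f$ is bijective on $H^0$ and surjective on $H^{-1}$. So we can write $\bar P=P^\flat\oplus R[1]$, where $R$ is a vector space, $\bar f$ vanishes on $R[1]$, and $P^\flat\simeq\tau_{\geq-1}\bar\sF$. By duality, any surgery on $\bar\sF$ along $P^\flat$ has acyclic result. Take the orthogonal sum of such a surgery with the one given by a skew form of corank $\leq1$ on $R$. This is a null-homotopy of $\bar f^*q$ for which $H^{-1}$ of the result has dimension $\leq1$.

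By the transitivity in Construction~\ref{constr:presentation}, this null-homotopy is $\bar h+\Psi$ for some $\Psi\in\V\otimes\kappa$. By semicontinuity, $\dim H^{-1}(\bar G_1)\leq1$ on a nonempty open subset of $\V\otimes\kappa$, and hence for general $\Psi\in\V$. For such $\Psi$ the module $(H^{-1}G_1)_\eta$ is cyclic of rank one, so it is free. Its map to $M_\eta$ is invertible on the punctured spectrum, hence invertible. This proves the claim.

Now $Z\cap U$ is dense in $Z$, and it is the degeneracy scheme of $\Phi+\Psi|_{\ker A}$. By Lemma~\ref{lem:bertini}(2), the Cohen--Macaulay scheme $Z$ is reduced, and on each geometric component of $W$ it is irreducible or finite. These components are disjoint because $W$ is normal. So the connected components of $Z$ are integral. The same argument, applied to the presentation $A+B$ of the zero sheaf, treats $Z'$. This proves (1).

\emph{Step 4: the affine case.}
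Here $P_0$, $P_1$ and $M$ are trivial. We take for $B$ a coordinate projection, so that $\ker(A+B)$ is free. Then $Z'=Z(\Phi')$ for a skew matrix $\Phi'$ on $W$. Let $J$ be a constant skew matrix of corank $1$, and let $\Psi'$ be a general constant skew matrix. By Lemma~\ref{lem:bertini}(1), applied where $t(1-t)\neq0$, the degeneracy scheme of
\[
(1-t)\Phi'+tJ+t(1-t)\Psi'
\]
is a concordance from $Z'$ to the empty subscheme.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generation}]
By Lemma~\ref{lem:onto}, a given class comes from $\GW^c_{Y_0}(X,L)$ for some reduced $Y_0$ of pure codimension $c$. For $e$ large, choose general sections $s_1,\dots,s_c$ of $\mathcal I_{Y_0}(e)$, and put
\[
Y=V(s_1,\dots,s_c)\ \subset\ W=V(s_1,\dots,s_{c-3}).
\]
By Bertini's theorem, both are complete intersections that are smooth outside $Y_0$. They are also smooth at the generic points of $Y_0$, where the $s_i$ form a regular system of parameters. By Lemma~\ref{lem:middle}, our class is a combination of symmetric sheaves on $Y$. By Proposition~\ref{prop:deform}, each of these has class $[Z]-[Z']$. Finally, the class of a subscheme is the sum of the classes of its connected components.
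\end{proof}

\section{Concordance classes on affine varieties}

In this section $X$ is affine and $L=\sO_X$. We trivialize the relative dualizing sheaf of a complete intersection by means of its equations. Let $\Gor^c(X)$ and $\Sym^c(X)$ be the sets of concordance classes of oriented Gorenstein subschemes and of symmetric sheaves of codimension $c$.

\begin{thm}\label{thm:affine}
Let $X$ be a smooth affine variety and $c\geq3$. Then the map
\[
\Gor^c(X)\to\kq^{2c,c}(X),\qquad Z\mapsto[Z],
\]
is bijective. Every class is represented by a disjoint union of integral subschemes.
\end{thm}

We first prove the analogous statement for $\Sym^c(X)$. We then use Pfaffians to construct a retraction of $\Gor^c(X)\to\Sym^c(X)$.

\begin{prop}\label{prop:sym}
Under orthogonal sum, $\Sym^c(X)$ is a group, and $\Sym^c(X)\to\kq^{2c,c}(X)$ is an isomorphism. If $Y$ is a complete intersection of codimension $c$, the classes of $\sO_Y$-modules form a subgroup.
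\end{prop}

\begin{proof}
Let $\mathrm{CM}^c$ be the exact category of Cohen--Macaulay sheaves of pure codimension $c$. Suppose that a symmetric sheaf $\sF$ has a Lagrangian $K$ in $\mathrm{CM}^c$. The submodule
\[
t^{-1}K[t]+t\sF[t]\subset\sF[t^{\pm1}]
\]
is an extension of $DK[t]$ by $K[t]$, and it is its own dual for the extended form. It is a concordance between $\hyp K$ and $\sF$.

Let $\sF$ be a module over $Y=V(s_1,\dots,s_c)$; every symmetric sheaf is one for some complete intersection $Y$. Choose an exact sequence $0\to K\to\sO_Y^r\to\sF\to0$, so that $K\in\mathrm{CM}^c$. Then $K\oplus D\sF$ is a Lagrangian of $\hyp\sO_Y^r$, whence
\[
\sF\perp(-\sF)\perp\hyp K\ \simeq\ \hyp\sF\perp\hyp K\ \sim\ \hyp\sO_Y^r.
\]
Replacing $s_1$ by $(1-t)s_1+t$ shows that $\hyp\sO_Y\sim0$. So $\sF$ has an inverse, which is again an $\sO_Y$-module.

The category $D^b(\mathrm{CM}^c)$ is equivalent to the category of perfect complexes with support of codimension $\geq c$ \cite{Mandal}. An exact category with duality has the same Grothendieck--Witt group as its category of bounded complexes \cite{Schlichting10}. So $\GW^c_{(c)}(X)$ is generated by symmetric sheaves, subject only to additivity and to the relations $[\sF]=[\hyp K]$ for Lagrangians $K$. We obtain surjective homomorphisms
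\[
\GW^c_{(c)}(X)\to\Sym^c(X)\to\kq^{2c,c}(X).
\]

Let $\xi$ be in the kernel of the composite, and take $\Sigma$ and a class on $X\times\A^1$ as in Lemma~\ref{lem:kernel}. By prime avoidance, $\Sigma$ lies in an admissible complete intersection of codimension $c$. By Lemma~\ref{lem:middle}, the class is a combination of concordances of symmetric sheaves. Its two restrictions $\xi$ and $0$ therefore agree in $\Sym^c(X)$.
\end{proof}

\begin{defn}
A \emph{model} of a symmetric sheaf $\sF$ of codimension $c\geq3$ consists of:
\begin{itemize}
\item elements $s_1,\dots,s_{c-3}\in\Ann\sF$ defining a subscheme $W$ of codimension $c-3$;
\item a presentation $f\colon P\to\sF$ by free $\sO_W$-modules;
\item a null-homotopy $h$ for which the scheme $Z(\Phi)$ of Construction~\ref{constr:presentation} has codimension $3$;
\item a trivialization of the line bundle $M$ of the Pfaffian object $G=\sF_{f,h}$.
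\end{itemize}
The quotient $\Pf(G)$ of $M=\sO_W$ defines an oriented Gorenstein subscheme of $X$, which we call the \emph{subscheme of the model}.
\end{defn}

The last item can always be supplied. Bases of $P_0$ and $P_1$ trivialize $\det E$, and the Pfaffians of $\Phi$ then trivialize $M$ outside codimension $3$, hence on $W$. We call this the \emph{Pfaffian trivialization}.

\begin{lem}\label{lem:models}
\leavevmode
\begin{enumerate}
\item Every symmetric sheaf has a model. Every concordance of symmetric sheaves has a model that restricts to models at both ends.
\item The subschemes of any two models of $\sF$ are concordant.
\item Every oriented Gorenstein subscheme $Z$ is the subscheme of a model of $\theta_Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $W$ by prime avoidance; for a concordance, choose it to meet the ends properly. Take any free presentation and any null-homotopy, and add to the latter a general constant skew matrix. Lemma~\ref{lem:bertini}(1) applies on the complement of the support, and also on its ends.

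(2) Index the two models by $i=0,1$, with equations $s_j^{(i)}$, subschemes $W_i$ and presentations $P^{(i)}$. We construct a model of the constant concordance $\sF[t]$ that interpolates between them. Put $\pi=t(1-t)$, and let $W\subset X\times\A^1$ be defined by
\[
(1-t)s_j^{(0)}+ts_j^{(1)}+\pi a_j\qquad(1\leq j\leq c-3),
\]
where the $a_j$ are general linear combinations of generators of $\Ann\sF$. Then $W$ has codimension $c-3$, and its ends are the Cartier divisors $W_0$ and $W_1$.

Choose a free presentation $P$ of $\sF[t]$ on $W$. By Fitting's lemma, two free presentations of a module become homotopy equivalent, over that module, after adding zero relations. Thus
\[
P|_{W_i}\oplus\sO^{m}[1]\simeq P^{(i)}\oplus\sO^{m_i}[1].
\]
All the presentations have odd rank, so $m\equiv m_i\pmod2$. We may take $m$ even and independent of $i$, and we absorb $\sO^m[1]$ into $P$. A nondegenerate skew form on $\sO^{m_i}$ contributes an acyclic summand to the surgery. We thus get null-homotopies on the $P|_{W_i}$ whose surgeries are the Pfaffian objects of the two models.

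The Pfaffian trivializations on $W_0$ and $W_1$, taken with respect to bases of $P$, may differ from the given ones by units. To correct this, add one more summand $\sO^2[1]$ to $P$, with the skew form $\left(\begin{smallmatrix}0&w_i\\-w_i&0\end{smallmatrix}\right)$ over $W_i$. This multiplies the Pfaffian trivialization by an arbitrary unit $w_i$, and changes nothing else.

Skew matrices act transitively on null-homotopies, and they lift from $W_0\sqcup W_1$ to $W$. So our null-homotopies on the ends extend to a null-homotopy $h$ on $W$. Replace $h$ by $h+\pi\Psi$ for a general constant skew matrix $\Psi$. The degeneracy scheme then has codimension $3$ where $\pi\ne0$, by Lemma~\ref{lem:bertini}(1), and it has codimension $3$ in the ends by hypothesis. With the Pfaffian trivialization, we have a model of $\sF[t]$. By Lemma~\ref{lem:pf}(3), its subscheme is the required concordance.

(3) Choose $W\supset Z$, and let $I\subset\sO_W$ be the ideal of $Z$. Surgery along $\sO_W\to\theta_Z=\sO_Z$ gives the Pfaffian object
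\[
G=\fib(I[1]\to\sO_W[3]),
\]
with $H^{-1}G=I$ and $H^{-2}G=\sO_W$. The reverse surgery is the one along $\sO_W[2]\to G$. Hence $\Pf(G)=\theta_Z$, as a symmetric quotient of $\sO_W$.

It remains to obtain $G$ from a presentation. Choose a free module $F$ and a map $F[1]\to G$ that is surjective on $H^{-1}$. As $W$ is affine, we can perform surgery along it. Then undo this by the reverse surgery, which is along $F^*[1]$. By Construction~\ref{constr:surgery}(2), the three surgeries compose to a single surgery on $\theta_Z$ with result $G$. It is along a complex $[F\oplus F^*\to\sO_W]$ in which $F$ maps onto $I$. This complex has odd rank, so it is a presentation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Send a symmetric sheaf to the subscheme of any of its models. By Lemma~\ref{lem:models}(1) and (2), together with Lemma~\ref{lem:pf}(3), this gives a well-defined map $\Sym^c(X)\to\Gor^c(X)$. By Lemma~\ref{lem:models}(3), it is a left inverse to $Z\mapsto\theta_Z$. Injectivity now follows from Proposition~\ref{prop:sym}.

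For surjectivity, take a class in $\kq^{2c,c}(X)$ and choose $Y\subset W$ as in the proof of Theorem~\ref{thm:generation}. By Lemma~\ref{lem:middle} and the last assertion of Proposition~\ref{prop:sym}, the class is $[\sF]$ for a single symmetric sheaf on $Y$. By Proposition~\ref{prop:deform}(2), $[\sF]=[Z]$ for an oriented $Z$ whose connected components are integral.
\end{proof}

\section{Consequences for algebraic cycles and Witt groups}

The maps $\kq\to\mathrm{kgl}\to\mathrm H\Z$ induce $\kq^{2c,c}(X,L)\to\CH^c(X)$. This sends a Poincar\'e object supported in codimension $\geq c$ to the cycle of its underlying complex. In particular, it sends $[Z]$ to the fundamental cycle of $Z$. In what follows, subvarieties are integral.

\begin{cor}\label{cor:cycles}
Let $X$ be smooth and quasi-projective, and let $c\geq3$. The subgroup of $\CH^c(X)$ generated by subcanonical Gorenstein subvarieties is the sum over $L\in\operatorname{Pic}X$ of the images of $\kq^{2c,c}(X,L)$. It contains $2\,\CH^c(X)$.
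\end{cor}

\begin{proof}
A Gorenstein subvariety is subcanonical if and only if it has an $L$-orientation for some $L$. So the first assertion follows from Theorem~\ref{thm:generation}. For any subvariety $V$ of codimension $c$, the object $\hyp\sO_V$ has cycle $2[V]$.
\end{proof}

\begin{cor}
Let $X$ be smooth and quasi-projective. The kernel of $\Witt(X,L)\to\Witt(k(X))$ is generated by the classes of $L$-oriented Gorenstein subvarieties of codimension $4$.
\end{cor}

\begin{proof}
By localization and d\'evissage \cite{BW}, a class in $\Witt^i$ with supports in codimension $\geq j$ lifts to supports in codimension $\geq j+1$ unless $i\equiv j\pmod4$. So a generically trivial class in $\Witt=\Witt^4$ comes from $\GW^4_{(4)}(X,L)$. The map from this group to $\Witt^4(X,L)$ factors through $\kq^{8,4}(X,L)$, and Theorem~\ref{thm:generation} applies.
\end{proof}

For the rest of the paper, $k=\CC$ and $X$ is the Grassmannian of $m$-planes in $\CC^{m+n}$. Let $c_i$ be the Chern classes of the quotient bundle $Q$, so that $c_1$ is the hyperplane class.

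Let $\Sq^2\colon\CH^c/2\to\CH^{c+1}/2$ be the Steenrod square \cite{Brosnan}. It is a derivation, and $\Sq^2c_i=c_1c_i+(i-1)c_{i+1}$. For a subvariety $Z$ with normalization $\tilde Z$, the class $\Sq^2[Z]$ is the pushforward of the Weil divisor class $K_{\tilde Z/X}$.

\begin{thm}\label{thm:grass}
Let $c\geq3$ and $m\geq c+2$, and let $n$ be large in terms of $c$. The subgroup of $\CH^c(X)$ generated by all Gorenstein subvarieties is
\[
\{z\in\CH^c(X):\Sq^2z\in c_1\cdot\CH^c(X)/2\}.
\]
For $c\geq4$ it is a proper subgroup: it does not contain $c_c$ if $c$ is even, nor $c_2c_{c-2}$ if $c$ is odd.
\end{thm}

As in \cite{HRT}, the obstruction comes from a theorem of Barth--Lefschetz type.

\begin{lem}\label{lem:lefschetz}
Let $Z\subset X$ be a subvariety of codimension $c$, with $n$ large in terms of $c$. Then every line bundle on $Z$ becomes a power of the Pl\"ucker bundle on $\tilde Z$.
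\end{lem}

\begin{proof}
Let $H=\Hom(\CC^m,\CC^{m+n})$. The injective maps form a $\mathrm{GL}_m$-torsor $H^\circ\to X$, and $H-H^\circ$ has codimension $n+1$. Let $Z'\subset\PP(H)$ be the closure of the projectivized preimage of $Z$. A general linear subspace $\PP^n\subset\PP(H)$ consists of injective maps, and it meets $Z'$ in a subvariety $V$ of codimension $c$.

By a theorem of Lyubeznik \cite{Lyubeznik}, an irreducible subvariety $V\subset\PP^n$ of codimension $c$ has $H^i(\PP^n,V;\Z/\ell)=0$ for all primes $\ell$ and all $i<\lfloor n/c\rfloor$. For large $n$, we deduce that $H^1(V,\Z)=0$ and that the hyperplane class generates $H^2(V,\Z)$. The group $\operatorname{Pic}^0V$ is then torsion-free, hence unipotent, so it maps trivially to the abelian variety $\operatorname{Pic}^0\tilde V$. Our line bundle therefore becomes $\sO_{\PP(H)}(b)$ on $\tilde V$, for some $b$.

The class group of a normal projective variety of dimension $\geq3$ injects into that of a general member of an ample base point free linear system \cite{RS}. Applying this repeatedly to $\tilde Z'$, we find that the line bundle is trivial on $\tilde Z\times_XH^\circ$. As $\tilde Z$ is normal, it then comes from a character of $\mathrm{GL}_m$.
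\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grass}]
Let $Z$ be a Gorenstein subvariety. The pullback of $\omega_{Z/X}$ to $\tilde Z$ differs from $K_{\tilde Z/X}$ by the conductor divisor. This divisor pushes forward to an even cycle, because the conductor of a reduced one-dimensional Gorenstein ring has colength $2\delta$ in the normalization. So $\Sq^2[Z]=c_1(\omega_{Z/X})\cap[Z]$. By Lemma~\ref{lem:lefschetz}, this is a multiple of $c_1\cdot[Z]$, which proves one inclusion.

For the other, note that $\CH^*(X)/(2,c_1)=\mathbf F_2[c_2,c_3,\dots]$ in degrees $\leq c+1$, with $\Sq^2c_{2i}=c_{2i+1}$ and $\Sq^2c_{2i+1}=0$. This verifies the two examples. It also shows that the cohomology of $\Sq^2$ on this ring is $\mathbf F_2[c_2^2,c_4^2,\dots]$. By Corollary~\ref{cor:cycles}, it remains to lift the following classes, modulo $2$, to twisted $\kq$-cohomology:
\begin{enumerate}
\item $\Sq^2[V]$ and $\Sq^2[V]+c_1[V]$, for Schubert varieties $V$ of codimension $c-1$;
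\item the monomials in the $c_{2i}^2$.
\end{enumerate}

For (1), let $L$ be the trivial bundle or the Pl\"ucker bundle. The class $\hyp\sO_V\in\GW^c_V(X,L)$ vanishes at the generic point of $V$, since $\GW^1$ of a field is zero. By localization, it comes from a class supported on a proper closed subset of $V$. As $V$ is normal and Cohen--Macaulay, the underlying class in $G_0(V)$ is $[\sO_V]-[\omega_{V/X}\otimes L]$. The associated cycle is $-K_{V/X}-c_1(L)\cap[V]$, as required.

For (2), the ring spectrum $\kq$ is $\mathrm{SL}$-oriented \cite[Remark~7.10]{HJNY}. So symplectic bundles have Borel classes in $\kq$, which lift their even Chern classes up to sign \cite{PW}. It suffices to observe that $c_{4i}(Q\oplus Q^*)\equiv c_{2i}^2\pmod2$.
\end{proof}

\begin{rem}\label{rem:two}
Theorem~\ref{thm:generation} fails for $c=2$ on large Grassmannians. A Gorenstein subvariety $Z$ of codimension $2$ is a local complete intersection, say with normal bundle $N$. By Lemma~\ref{lem:lefschetz}, the first reduced power modulo $3$ satisfies
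\[
P^1[Z]=(c_1(N)^2-2c_2(N))\cap[Z]=a^2c_1^2[Z]-2[Z]^2
\]
for some integer $a$, so it is decomposable. On the other hand, $P^1c_2\equiv c_4$ modulo decomposables. Hence $2c_2$ is not a combination of Gorenstein subvarieties, although it lifts to $\kq^{4,2}(X)$.
\end{rem}

\begin{thebibliography}{HJNY22}

\bibitem[AF22]{AF} A.~Asok and J.~Fasel, \emph{Euler class groups and motivic stable cohomotopy}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[Bac17]{Bachmann} T.~Bachmann, \emph{The generalized slices of Hermitian K-theory}, J. Topol. \textbf{10} (2017).

\bibitem[BW02]{BW} P.~Balmer and C.~Walter, \emph{A Gersten--Witt spectral sequence for regular schemes}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{35} (2002).

\bibitem[BH61]{BH} A.~Borel and A.~Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961).

\bibitem[Bou65]{Bourbaki} N.~Bourbaki, \emph{Alg\`ebre commutative}, Chapitre VII, Hermann, 1965.

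\bibitem[Bro03]{Brosnan} P.~Brosnan, \emph{Steenrod operations in Chow theory}, Trans. Amer. Math. Soc. \textbf{355} (2003).

\bibitem[BE77]{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. \textbf{99} (1977).

\bibitem[CDH$^+$20]{CDH} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus and W.~Steimle, \emph{Hermitian K-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem[EPW01]{EPW} D.~Eisenbud, S.~Popescu and C.~Walter, \emph{Lagrangian subbundles and codimension 3 subcanonical subschemes}, Duke Math. J. \textbf{107} (2001).

\bibitem[Gil07]{Gille} S.~Gille, \emph{A general d\'evissage theorem for coherent Witt groups}, Arch. Math. \textbf{88} (2007).

\bibitem[HRT74]{HRT} R.~Hartshorne, E.~Rees and E.~Thomas, \emph{Nonsmoothing of algebraic cycles on Grassmann varieties}, Bull. Amer. Math. Soc. \textbf{80} (1974).

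\bibitem[HJNY22]{HJNY} M.~Hoyois, J.~Jelisiejew, D.~Nardin and M.~Yakerson, \emph{Hermitian K-theory via oriented Gorenstein algebras}, J. reine angew. Math. \textbf{793} (2022).

\bibitem[Kle69]{Kleiman} S.~Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[KV24]{KV} J.~Koll\'ar and C.~Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. \textbf{200} (2024).

\bibitem[Lev08]{Levine} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. \textbf{1} (2008).

\bibitem[Lyu93]{Lyubeznik} G.~Lyubeznik, \emph{\'Etale cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{137} (1993).

\bibitem[Man17]{Mandal} S.~Mandal, \emph{Witt, GW, K-theory of quasi-projective schemes}, J. Pure Appl. Algebra \textbf{221} (2017).

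\bibitem[MNP99]{MNP} J.~Migliore, U.~Nagel and C.~Peterson, \emph{Buchsbaum--Rim sheaves and their multiple sections}, J. Algebra \textbf{219} (1999).

\bibitem[Mor12]{Morel} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[PW22]{PW} I.~Panin and C.~Walter, \emph{Quaternionic Grassmannians and Borel classes in algebraic geometry}, St. Petersburg Math. J. \textbf{33} (2022).

\bibitem[Ran80]{Ranicki} A.~Ranicki, \emph{The algebraic theory of surgery I. Foundations}, Proc. London Math. Soc. \textbf{40} (1980).

\bibitem[RS06]{RS} G.~V. Ravindra and V.~Srinivas, \emph{The Grothendieck--Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Sch10]{Schlichting10} M.~Schlichting, \emph{The Mayer--Vietoris principle for Grothendieck--Witt groups of schemes}, Invent. Math. \textbf{179} (2010).

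\bibitem[Sch17]{Schlichting17} M.~Schlichting, \emph{Hermitian K-theory, derived equivalences and Karoubi's fundamental theorem}, J. Pure Appl. Algebra \textbf{221} (2017).

\bibitem[Tho54]{Thom} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954).

\bibitem[Wal96]{Walter} C.~Walter, \emph{Pfaffian subschemes}, J. Algebraic Geom. \textbf{5} (1996).

\end{thebibliography}

\end{document}
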